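\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\BN}{{\mathbb N}}
\newcommand{\La}{\Lambda}
\newcommand{\Shift}{\mathsf{\Sigma}}
\newcommand{\lotimes}{\otimes^{\mathsf L}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{\mathsf{R}Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Gpd}{\operatorname{Gpd}}
\newcommand{\Gfd}{\operatorname{Gfd}}
\newcommand{\Rfd}{\operatorname{Rfd}}

\theoremstyle{plain}
\newtheorem{itheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
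\theoremstyle{definition}
\newtheorem{chunk}[theorem]{}
\theoremstyle{remark}
\newtheorem{notes}[theorem]{Notes}
\numberwithin{equation}{theorem}

\begin{document}

\title{Gorenstein projectivity and Gorenstein flatness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gorenstein projective modules are shown to be Gorenstein flat over every
commutative noetherian ring, whatever its Krull dimension, and over every
module-finite algebra over such a ring. As a consequence, over commutative
noetherian rings Gorenstein projectivity localizes and descends along
faithfully flat maps. For general rings the implication is shown to fail,
without extra set-theoretic axioms: a counterexample exists over a
commutative coherent ring of cardinality $\aleph_\omega$, the least
possible for a coherent ring. The construction also yields a flat Gorenstein
projective module that is not projective, and a proof of a conjecture of
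Gruson on fields of rational functions.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Gorenstein homological algebra enlarges the classes of projective and of flat
modules by admitting cokernels in certain unbounded acyclic complexes. Projective
modules are flat, and a basic open question of the theory has been whether
this inclusion survives the enlargement. We settle the question for commutative
noetherian rings, where the answer is yes, and for arbitrary rings, where it is no.

Let $\La$ be a ring. An acyclic complex $T$ of projective $\La$-modules is
\emph{totally acyclic} if $\Hom_\La(T,P)$ is acyclic for all projective modules
$P$. The cokernels of the differentials of such complexes are the
\emph{Gorenstein projective} modules. The \emph{Gorenstein flat} modules are the
cokernels in those acyclic complexes $T$ of flat modules for which
$I\otimes_\La T$ is acyclic for all injective right modules $I$. Resolutions by
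these classes define dimensions $\Gpd_\La$ and $\Gfd_\La$.

Gorenstein projective modules are known to be Gorenstein flat when $\La$ is right
coherent and its flat modules have finite projective dimension; see
\cite[3.4]{Ho} and \cite{CFrH}. This covers commutative noetherian rings of finite
Krull dimension, by \cite{RG}, and coherent rings of cardinality less than
$\aleph_\omega$, by \cite{GJ}. Hypotheses of this kind recur throughout the
treatment of Gorenstein projective dimension in \cite{CFoH}. For noetherian
rings they can be dropped.

\begin{itheorem}\label{i:noeth}
Let $\La$ be a module-finite algebra over a commutative noetherian ring.
Every Gorenstein projective $\La$-module is Gorenstein flat, and every
$\La$-module has a special Gorenstein projective precover.
\end{itheorem}

This is part of Corollary~\ref{cor:gp}. It is deduced from the statement that one free
module, of countable rank, controls $\Tor$ against all injective modules; see
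Corollary~\ref{cor:test}.

Avramov, Iyengar, and Lipman \cite{AIL} removed
finite Krull dimension from results on the Gorenstein dimension of finitely
generated modules. Adapting an argument of Gabber, they invert one element and
bound a homological defect along a prime $\fp$ by the length of the Koszul complex
on generators of $\fp$. They then verify derived reflexivity at maximal ideals.
For a module $M$ that is not finitely generated $\Ext(M,-)$ does not localize, so
we carry out similar steps on its \emph{second} argument. The outcome is a bounded
complex of free modules, whose length depends on the chosen primes and not on
the dimension of the ring, and which is a Matlis dual.

Theorems~\ref{thm:descent} and \ref{thm:local} describe behavior under change of rings.
The first of them reads:

\begin{itheorem}\label{i:descent}
If $R\to S$ is a flat homomorphism of commutative noetherian rings, then
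$\Gpd_S(S\otimes_RM)\le\Gpd_RM$ holds for each $R$-module $M$. Equality holds when
the homomorphism is faithfully flat.
\end{itheorem}

The Koszul complexes above exist because ideals are finitely generated. Coherence
is not an adequate substitute, as Theorem~\ref{thm:coherent} shows:

\begin{itheorem}\label{i:counter}
Let $k$ be a field of cardinality at least $\aleph_\omega$. Over the coherent ring
\[
R=k[u,v,x_1,x_2,\dots]/(u,v)^2
\]
there is a Gorenstein projective module $M$ with $\Gfd_RM=\infty$. Its
localization at the prime ideal $(u,v)$ has infinite Gorenstein projective
dimension.
\end{itheorem}

A variant over a non-commutative ring, Theorem~\ref{thm:flat}, produces a module that is
flat and Gorenstein projective but not projective. Both examples depend on the
next result, proved in Section~\ref{sec:fractions}. It supplies the vanishing below
the critical degree in a conjecture of Gruson, and so completes the proof of that
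conjecture; see Corollary~\ref{cor:gruson}.

\begin{itheorem}\label{i:vanishing}
Let $n$ be a positive integer and $k$ a field of cardinality at least
$\aleph_{n-1}$. For each free module $F$ over $A=k[x_1,\dots,x_n]$ one has
\[
\Ext^i_A(k(x_1,\dots,x_n),F)=0\quad\text{for}\quad i<n\,.
\]
\end{itheorem}

All proofs are in ZFC. Modules are left modules unless specified otherwise,
and `finite' means finitely generated. Differentials lower degrees,
$\Shift$ is the shift, and $\Ext^n=\HH_{-n}\RHom$. The results on Gorenstein
dimensions that we quote are stated in Appendix~\ref{app}.

\section{A free test module}\label{sec:test}

In Sections \ref{sec:test} through \ref{sec:base}, \emph{$R$ is a commutative
noetherian ring and $\La$ is an $R$-algebra that is finite as an $R$-module}.
We write $\La^{(\BN)}$ for the free module of countably infinite rank, and
$E_R(-)$ for injective hulls. Each prime ideal $\fp$ of $R$ defines an injective
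right $\La$-module
\[
J(\fp)=\Hom_R(\La,E_R(R/\fp))\,.
\]

\begin{theorem}\label{thm:window}
Let $\fp$ be a prime ideal of $R$ generated by $g$ elements, let $\fm$ be a maximal
ideal containing $\fp$, and set $e=\dim(R/\fp)_\fm$.

If a complex $M$ of $\La$-modules has $\Tor_i^\La(J(\fp),M)\ne0$, then
\[
\Ext^n_\La(M,\La^{(\BN)})\ne0\quad\text{for some $n$ with}\quad i\le n\le i+e+g+1\,.
\]
\end{theorem}

The proof uses three standard constructions. A module is \emph{$\fa$-torsion} if each
of its elements is annihilated by a power of the ideal $\fa$.

\begin{chunk}\label{koszul}
Let $K$ be the Koszul complex on $x_1,\dots,x_g\in R$; it lies in degrees
$0,\dots,g$. If a complex $Y$ has $(x_1,\dots,x_g)$-torsion homology, then
\[
\HH_i(Y)\ne0\quad\text{implies}\quad\HH_i(\Hom_R(K,Y))\ne0\,.
\]

Indeed, for $g=1$ the module $\HH_i(\Hom_R(K,Y))$ maps onto the kernel of $x_1$ on
$\HH_i(Y)$, which is not zero. Applying $\Hom_R(K(x_1),-)$ preserves the torsion
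hypothesis, so the general case follows by induction.
\end{chunk}

\begin{chunk}\label{cech}
For a sequence $y=y_1,\dots,y_e$ in $R$ set $C(y)=\bigotimes_j(R\to R_{y_j})$, with
each factor in degrees $0$ and $-1$. For every complex $Y$ the homology of
$C(y)\otimes_RY$ is $(y)$-torsion. When $\HH(Y)$ is $(y)$-torsion, the natural map
$C(y)\otimes_RY\to Y$ is a quasi-isomorphism.

For $w\in R$ the module $R_w$ has a free resolution
$R[t]\xrightarrow{1-wt}R[t]$, in degrees $1$ and $0$. Hence $R\to R_{y_j}$ is resolved by
\[
R\oplus R[t]\longrightarrow R[t]\,,\qquad (r,f)\mapsto r+(1-y_jt)f\,,
\]
in degrees $0$ and $-1$. Tensoring these resolutions gives a quasi-isomorphism
$F\to C(y)\otimes_RR_w$, where $F$ is a complex of countably generated free
$R$-modules concentrated in degrees $-e,\dots,1$. Both complexes are bounded and
consist of flat modules, so the map remains a quasi-isomorphism after
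tensoring with any complex.
\end{chunk}

\begin{chunk}\label{duality}
Let $\fm=(z)$ be a maximal ideal and $S$ the completion of $R_\fm$. The ring $S$ has a
dualizing complex $D$ with
\[
D_i=\bigoplus_{\dim S/\fq=i}E_S(S/\fq)\,;
\]
see \cite[Ch.~V]{Ha}. The subcomplex $E=D_0$ is a faithfully injective $S$-module.

Let $L$ be a bounded complex of finite $\La$-modules and set $X=\Hom_R(L,D)$. This is a
complex of right $S\otimes_R\La$-modules, whose homology is finite over $S$. There
are $\La$-linear quasi-isomorphisms
\begin{align*}
C(z)\otimes_RL&\longrightarrow C(z)\otimes_R(S\otimes_RL)
\longrightarrow C(z)\otimes_R\Hom_S(X,D)\\
&\longrightarrow\Hom_S(X,C(z)\otimes_RD)\longleftarrow\Hom_S(X,E)\,.
\end{align*}
The first map is one because $S$ is flat and the source has $\fm$-torsion homology.
The second is one because $S\otimes_RL$ is derived $D$-reflexive over $S$. For the third,
note that $D$ and $C(z)\otimes_RD$ are bounded complexes of injective $S$-modules.
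To test the map one may thus forget $\La$ and replace $X$ by a resolution by
finite free $S$-modules, and then it is bijective. The last map is induced by
$E\to C(z)\otimes_RD$. That is a quasi-isomorphism of bounded complexes of injective
modules, hence a homotopy equivalence.

By adjunction, for each complex $M$ of $\La$-modules and each $n$ one obtains
\begin{equation}\label{eq:duality}
\Ext^n_\La(M,C(z)\otimes_RL)\cong\Hom_S(\HH_n(X\lotimes_\La M),E)\,.
\end{equation}
\end{chunk}

\begin{proof}[Proof of Theorem \emph{\ref{thm:window}}]
Let $K$ be the Koszul complex on $g$ generators of $\fp$. Set $L=K\otimes_R\La$ and
adopt the notation of \ref{duality}.

We first find a short free model for $C(z)\otimes_RL$. Choose $y=y_1,\dots,y_e$ in $\fm$
that form a system of parameters of $(R/\fp)_\fm$. Then $\fm$ is a minimal prime of
$\fp+(y)$. Let $\fb$ be the intersection of the other minimal primes, with $\fb=R$ if
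there are none, and pick $w\in\fb\smallsetminus\fm$. Set
\[
N=C(y)\otimes_RR_w\otimes_RL\,.
\]
The homology of $N$ is $(\fp+(y))$-torsion, hence $w\fm$-torsion. As $w$ acts bijectively
on it, it is $\fm$-torsion. Since $(y)\subseteq\fm$ and $w\notin\fm$, we get from
\ref{cech} quasi-isomorphisms
\[
N\longleftarrow C(z)\otimes_RN\longrightarrow C(z)\otimes_RR_w\otimes_RL
\longleftarrow C(z)\otimes_RL\,.
\]
Thus, again by \ref{cech}, in the derived category of $\La$ the complex $C(z)\otimes_RL$
is isomorphic to $N'=F\otimes_RK\otimes_R\La$. The modules $N'_j$ are direct summands
of $\La^{(\BN)}$, and they are zero unless $-e\le j\le g+1$.

Next we localize $X$. As $\dim S/\fp S=e$, there is a prime $\fq$ of $S$, minimal over
$\fp S$, with $\dim S/\fq=e$. Flatness gives $\fq\cap R=\fp$. The complex $D_\fq$
contains $\Shift^eE_S(S/\fq)$ as a subcomplex. The quotient is bounded, and its
components are direct sums of modules $E_S(S/\fq')$ with $\fq'\subsetneq\fq$.
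Such a prime $\fq'$ does not contain $\fp$, so one of the generators of $\fp$ acts
bijectively on $E_S(S/\fq')$. Therefore $\Hom_R(L,-)$ takes the quotient to an
acyclic complex, and one has
\[
X_\fq\cong\Hom_R(L,D_\fq)\simeq\Shift^e\Hom_R(L,E_S(S/\fq))\,.
\]
The $R$-module $E_S(S/\fq)$ is injective, because $S$ is flat, and it contains $R/\fp$.
So it has $E_R(R/\fp)$ as a direct summand. It follows that
\[
\Shift^e\Hom_R(K,J(\fp)\lotimes_\La M)
\quad\text{is a direct summand of}\quad (X\lotimes_\La M)_\fq\,.
\]

The homology of $J(\fp)\lotimes_\La M$ is $\fp$-torsion, and is non-zero in degree $i$.
Now \ref{koszul} yields $\HH_{i+e}(X\lotimes_\La M)\ne0$, so \eqref{eq:duality} gives
$\Ext^{i+e}_\La(M,N')\ne0$. Filtering $N'$ by its brutal truncations, one finds an
integer $j$ with $-e\le j\le g+1$ and $\Ext^{i+e+j}_\La(M,N'_j)\ne0$. The number
$n=i+e+j$ is the desired one.
\end{proof}

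\begin{corollary}\label{cor:test}
Let $M$ be a complex of $\La$-modules and $s$ an integer. If
$\Ext^n_\La(M,\La^{(\BN)})=0$ holds for all $n>s$, then $\Tor^\La_n(I,M)=0$ holds
for all $n>s$ and all injective right $\La$-modules $I$.
\end{corollary}

\begin{proof}
The module $I$ embeds $\La$-linearly into $\Hom_R(\La,E_R(I))$, so it is a direct summand
of it. As $E_R(I)$ is a direct sum of modules $E_R(R/\fp)$ and $\La$ is finite over $R$,
the module $\Hom_R(\La,E_R(I))$ is a direct sum of modules $J(\fp)$. The theorem applies
to each of these.
\end{proof}

\begin{notes}
The use of $K$ and of the element $w$ resembles the proof of \cite[1.1]{AIL}.
Testing total acyclicity by tensoring with a dualizing complex goes back to
J{\o}rgensen \cite{Jo} and to Iyengar and Krause \cite{IK}. Over local rings,
Esmkhani and Tousi \cite{ET} use the dualizing complex of the completion.
The point here is that the Matlis dual of $X$ has finite projective dimension over
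$\La$ itself, even though $R_\fm$ may have infinite projective dimension over $R$.

One cannot replace $\La^{(\BN)}$ with $\La$. If $R$ is a complete discrete valuation
ring with field of fractions $Q$, then $\RHom_R(Q,R)=0$ while $Q\otimes_RQ\ne0$.
\end{notes}

\section{Total acyclicity}\label{sec:tac}

We write $(-)^+$ for the functor $\Hom_{\mathbb Z}(-,\mathbb Q/\mathbb Z)$.

\begin{chunk}\label{pure}
If $F$ is a flat $\La$-module, then $F^+$ is injective, $F^{++}$ is flat, and the
natural map $F\to F^{++}$ is a pure monomorphism; see \ref{a:coherent}. Its cokernel is
thus flat. Iteration produces an exact sequence
\[
0\to F\to G_0\to G_{-1}\to\cdots
\]
of flat modules, with flat cycles, in which $G_j=I_j^+$ for injective right modules $I_j$.
\end{chunk}

\begin{theorem}\label{thm:tac}
For an acyclic complex $T$ of projective $\La$-modules the following conditions are
equivalent.
\begin{enumerate}[\quad\rm(i)]
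\item $T$ is totally acyclic.
\item $\Hom_\La(T,\La^{(\BN)})$ is acyclic.
\item $I\otimes_\La T$ is acyclic for each injective right $\La$-module $I$.
\item $\Hom_\La(T,F)$ is acyclic for each flat $\La$-module $F$.
\end{enumerate}
\end{theorem}

\begin{proof}
The implications (iv)$\implies$(i)$\implies$(ii) are clear.

(ii)$\implies$(iii). Fix $j$ and set $M=\Coker(T_{j+1}\to T_j)$. The complex
$\Shift^{-j}T_{\geqslant j}$ is a projective resolution of $M$, so
$\Ext^n_\La(M,\La^{(\BN)})=0$ for $n>0$. Corollary~\ref{cor:test} gives
$\HH_{j+1}(I\otimes_\La T)=\Tor_1^\La(I,M)=0$.

(iii)$\implies$(iv). Take $F\to G$ as in \ref{pure}. Each complex
$\Hom_\La(T,G_j)\cong(I_j\otimes_\La T)^+$ is acyclic, hence so is
$\Hom_\La(T,G_{\geqslant-n})$ for every $n$. These complexes form a tower with
surjective maps, so its limit $\Hom_\La(T,G)$ is acyclic. By \ref{a:neeman}, the functor
$\Hom_\La(T,-)$ takes the cone of $F\to G$ to an acyclic complex. Thus
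$\Hom_\La(T,F)$ is acyclic.
\end{proof}

\begin{corollary}\label{cor:gp}
The following assertions hold.
\begin{enumerate}[\quad\rm(1)]
\item The Gorenstein projective $\La$-modules are precisely the PGF modules of
\emph{\ref{a:pgf}}. In particular they are Gorenstein flat, and
$\Gfd_\La M\le\Gpd_\La M$ holds for every module $M$.
\item If $M$ is Gorenstein projective and $F$ is flat, then $\Ext^n_\La(M,F)=0$ for $n>0$.
\item A flat Gorenstein projective $\La$-module is projective.
\item The Gorenstein projective modules form the left half of a complete hereditary
cotorsion pair. In particular, every module has a special Gorenstein projective precover.
\end{enumerate}
\end{corollary}

\begin{proof}
Parts (1) and (2) restate the theorem, and (4) follows from (1) and \ref{a:pgf}.
In (3), a surjection from a free module onto the given one has flat kernel, so it
splits by~(2).
\end{proof}

\begin{notes}
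The equivalence of (iii) and (iv) is known; see \cite{MS} and \cite{BGH}. What is new
is that (i) implies them.

Gorenstein projective precovers were constructed by J{\o}rgensen \cite{Jo} over rings
with dualizing complexes, and by Murfet and Salarian \cite{MS} over commutative
noetherian rings of finite Krull dimension. Cort\'es-Izurdiaga and \v{S}aroch
\cite{CS} obtain them over all rings under a large cardinal hypothesis.

Noetherian rings can have flat modules of infinite projective dimension. By
Osofsky's computation for regular local rings \cite{Os}, an example is the field of
fractions of Nagata's infinite dimensional regular domain, when the ground field
has cardinality at least $\aleph_\omega$.
\end{notes}

\section{Change of rings}\label{sec:base}

In this section $\La=R$. When $R\to S$ is flat, injective $S$-modules are injective
over $R$, and $\Tor^S_n(J,S\otimes_RM)\cong\Tor^R_n(J,M)$ holds for each $S$-module $J$.

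\begin{lemma}\label{lem:gf}
Let $\{R\to S_\alpha\}$ be a family of flat homomorphisms of commutative noetherian rings,
such that each prime ideal of $R$ is contracted from some $S_\alpha$.

If $S_\alpha\otimes_RM$ is Gorenstein flat over $S_\alpha$ for each $\alpha$, then $M$
is Gorenstein flat.
\end{lemma}

\begin{proof}
Let $\mathsf G$ be the class of modules that satisfy the hypothesis, and take $M$ in it.
When $\fq\subset S_\alpha$ contracts to $\fp$, the module $E_R(R/\fp)$ is a direct summand
of $E_{S_\alpha}(S_\alpha/\fq)$. Hence $\Tor_n^R(I,M)=0$ holds for $n>0$ and every
injective $R$-module $I$.

Let $\varphi\colon M\to F$ be a flat preenvelope, see \ref{a:coherent}, and $C$ its cokernel.
Each $S_\alpha\otimes_RM$ embeds into a module that is flat over $S_\alpha$, and so over
$R$. Thus, every map $M\to S_\alpha\otimes_RM$ kills the kernel of $\varphi$. The
canonical maps are jointly injective, so $\varphi$ is injective. As $I^+$ is flat,
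$\Hom_R(\varphi,I^+)$ is surjective; that is, $I\otimes_R\varphi$ is injective. This gives
$\Tor_1^R(I,C)=0$. The module $S_\alpha\otimes_RC$ has Gorenstein flat dimension at most
one, so \ref{a:holm} shows that $C$ is in $\mathsf G$.

Repeating the construction yields a coresolution of $M$ by flat modules, with cokernels
in $\mathsf G$. Splice it with a free resolution of $M$. The resulting acyclic complex stays
acyclic under $I\otimes_R-$, because $\Tor_1^R(I,-)$ vanishes on all of its cokernels.
\end{proof}

\begin{theorem}\label{thm:descent}
For a flat homomorphism $R\to S$ of commutative noetherian rings and an $R$-module $M$
one has
\[
\Gpd_S(S\otimes_RM)\le\Gpd_RM\,,
\]
with equality if $S$ is faithfully flat. In particular, Gorenstein projectivity
localizes, and it can be checked on an open cover of $\operatorname{Spec}R$.
\end{theorem}

\begin{proof}
Flat base change takes syzygies to syzygies. In view of \ref{a:holm}, it suffices to prove
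ascent and descent of Gorenstein projectivity.

Let $T$ be totally acyclic over $R$. A projective $S$-module $P$ is flat over $R$, so
$\Hom_S(S\otimes_RT,P)\cong\Hom_R(T,P)$ is acyclic by Theorem~\ref{thm:tac}. Thus the
acyclic complex $S\otimes_RT$ is totally acyclic.

Assume that $S$ is faithfully flat and $S\otimes_RM$ is Gorenstein projective.
By Corollary~\ref{cor:gp}(1) and Lemma~\ref{lem:gf} the module $M$ is Gorenstein flat, so
\ref{a:pgf} provides an exact sequence
\[
0\to M\to F\to L\to0
\]
with $F$ flat and $L$ Gorenstein projective. The flat $S$-module $S\otimes_RF$ is an extension
of Gorenstein projective modules, so it is projective by \ref{a:holm} and
Corollary~\ref{cor:gp}(3). Projectivity descends along faithfully flat maps
\cite[II.3.1.4]{RG}, so $F$ is projective. Now \ref{a:holm} shows that $M$ is Gorenstein
projective.
\end{proof}

Locally free modules need not be projective, so a criterion at maximal ideals has to
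include a global condition.

\begin{theorem}\label{thm:local}
For an $R$-module $M$ and an integer $s\ge0$ the following conditions are equivalent.
\begin{enumerate}[\quad\rm(i)]
\item $\Gpd_RM\le s$.
\item $\Gpd_{R_\fm}M_\fm$ is finite for each maximal ideal $\fm$, and $\Ext^n_R(M,F)=0$
holds for all $n>s$ and all flat $R$-modules $F$.
\end{enumerate}
\end{theorem}

\begin{proof}
Replacing $M$ with an $s$th syzygy, we may assume $s=0$.

(i)$\implies$(ii). Use Theorem~\ref{thm:descent} and Corollary~\ref{cor:gp}(2).

(ii)$\implies$(i). Taking $F=I^+$ one gets $\Tor_n^R(I,M)=0$ for $n>0$ and $I$ injective.
Each $M_\fm$ has finite Gorenstein flat dimension by Corollary~\ref{cor:gp}(1), so it is
Gorenstein flat by \ref{a:holm}. Lemma~\ref{lem:gf} shows that $M$ is Gorenstein flat.
By \ref{a:pgf} it is then the quotient of a Gorenstein projective module by a flat
submodule. That extension splits by hypothesis, so $M$ is Gorenstein projective.
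\end{proof}

The finiteness theorem of \cite{AIL}, recalled in \ref{a:rfd}, makes the global condition
automatic in the following situation. The case $S=R$ is \cite[6.3.4]{AIL}.

\begin{corollary}\label{cor:finite-type}
Let $S$ be a commutative $R$-algebra of finite type and $M$ a finite $S$-module.
Then $\Gpd_RM$ is finite if and only if $\Gpd_{R_\fm}M_\fm$ is finite for each maximal
ideal $\fm$ of $R$.
\end{corollary}

\begin{proof}
Only the `if' part needs proof, and we may assume that $M\ne0$ and that $S$ is a
polynomial ring over $R$. If an $R$-module $U$ has finite flat dimension, then so
does the $S$-module $S\otimes_RU$. Hence $r=\Rfd_RM\le\Rfd_SM<\infty$ holds, by
\ref{a:rfd}. The same reference gives $\Gfd_{R_\fm}M_\fm=\Rfd_{R_\fm}M_\fm\le r$.
Thus, a countably generated $r$th syzygy $N$ of $M$ satisfies $\Tor^R_n(I,N)=0$ for
$n>0$ and $I$ injective.

Let $F$ be flat, with coresolution $G$ as in \ref{pure}. The vanishing of $\Tor$ shows that
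$\Hom_R(N,G)$ computes $\Ext_R(N,F)$. Write $N$ as the union of an ascending sequence
of finite modules $N_j$, and set $U=\bigoplus_jN_j$. There is a pure exact sequence
$0\to U\to U\to N\to0$. As character modules are pure-injective, it induces an exact
sequence of complexes
\[
0\to\Hom_R(N,G)\to\Hom_R(U,G)\to\Hom_R(U,G)\to0\,.
\]
Since $G$ is a pure coresolution, $\Hom_R(U,G)$ has homology only in degree zero. We get
$\Ext^n_R(N,F)=0$ for $n\ge2$, so Theorem~\ref{thm:local} yields $\Gpd_RM\le r+1$.
\end{proof}

\begin{notes}
For a single faithfully flat map, Lemma~\ref{lem:gf} is due to Christensen, K\"oksal, and
Liang \cite{CKL}. For rings of finite Krull dimension, localization and flat base change
of Gorenstein projective dimension are treated in \cite{CFrH,CFoH}.
\end{notes}

\section{Fields of fractions}\label{sec:fractions}

If $A$ is a noetherian domain with field of fractions $Q$, then
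Theorem~\ref{thm:window}, applied with $\fp=0$, gives $\Ext^n_A(Q,A^{(\BN)})\ne0$ for some
$n$. In this section we show that the least such $n$ can be arbitrarily large,
and that for a coherent domain there may be none.

\begin{chunk}\label{subring}
Let $A'\subseteq A$ be domains with fields of fractions $Q'\subseteq Q$, and let $F$ be an
$A$-module with $\Ext^i_{A'}(Q',F)=0$ for $i<n$. One then has
\[
\Ext^i_A(Q,F)\cong
\begin{cases}
0&\text{for }i<n\,,\\
\Hom_A(Q,\Ext^n_{A'}(Q',F))&\text{for }i=n\,.
\end{cases}
\]

Indeed, $Q\lotimes_{A'}Q'\simeq Q$ holds, so adjunction gives an isomorphism
\[
\RHom_A(Q,F)\simeq\RHom_A(Q,\RHom_{A'}(Q',F))\,.
\]
\end{chunk}

\begin{theorem}\label{thm:vanishing}
Let $n$ be a positive integer, $k$ a field with $|k|\ge\aleph_{n-1}$, and $Q$ the field of
fractions of $A=k[x_1,\dots,x_n]$. Every free $A$-module $F$ satisfies
$\Ext^i_A(Q,F)=0$ for $i<n$.
\end{theorem}

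\begin{proof}
For $n=1$ the assertion is that $F$ has no non-zero divisible submodule. Assume the
theorem holds for some $n\ge1$. Set $\lambda=\aleph_{n-1}$, let $k$ be a field with
$|k|>\lambda$, and set $A=k[x_1,\dots,x_n,t]$. Write $F=A\otimes_kW$ for a $k$-vector
space $W$.

Choose a subfield $k'\subseteq k$ of cardinality $\lambda$, and let $Q'$ be the field of
fractions of $A'=k'[x_1,\dots,x_n]$. On the category of $k'$-vector spaces consider the
additive functor
\[
\Phi(U)=\Ext^n_{A'}(Q',A'\otimes_{k'}U)\,.
\]
It has the following properties.
\begin{enumerate}[\quad\rm(a)]
\item $\Phi$ preserves injective maps.
\item Each element of $\Phi(V)$ comes from $\Phi(U)$ for a subspace $U\subseteq V$ with
$|U|\le\lambda$.
\end{enumerate}
Property (a) holds because injective maps of vector spaces split. For (b), choose a free
resolution $G$ of $Q'$ over $A'$ with $|G_j|\le\lambda$ for all $j$. A cocycle
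$G_n\to A'\otimes_{k'}V$ takes values in $A'\otimes_{k'}U$ for some $U$ with
$|U|\le\lambda$, and it is a cocycle with values in that submodule.

Set $V=k[t]\otimes_kW$, so that $F=A'\otimes_{k'}V$ is free over $A'$. By the induction
hypothesis and \ref{subring}, it remains to prove $\Hom_A(Q,\Phi(V))=0$.

Let $\xi$ lie in the image of an $A$-linear map $Q\to\Phi(V)$. For $a\in k$ let
$\varepsilon_a\colon V\to W$ be evaluation at $t=a$. The element $t-a$ acts on $\Phi(V)$
through its action on $V$, and $\varepsilon_a\circ(t-a)=0$. As $\xi$ is divisible by $t-a$,
we obtain
\[
\Phi(\varepsilon_a)(\xi)=0\quad\text{for every}\quad a\in k\,.
\]
By (b), write $\xi=\Phi(\iota)(\eta)$, where $\iota\colon U\to V$ is the inclusion of a
$k'$-subspace with $|U|\le\lambda$. A non-zero element of $V$ is a polynomial in $t$ with
coefficients in $W$, so it is killed by only finitely many maps $\varepsilon_a$. Since
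$|k|>\lambda$, there is an $a\in k$ for which $\varepsilon_a\iota$ is injective. By (a)
the map $\Phi(\varepsilon_a\iota)$ is injective, and it kills $\eta$. Thus $\eta=0$, and
hence $\xi=0$.
\end{proof}

\begin{corollary}\label{cor:invisible}
If $|k|\ge\aleph_\omega$ and $Q$ is the field of fractions of $A=k[x_1,x_2,\dots]$, then
$\Ext^i_A(Q,F)=0$ holds for all integers $i$ and all free $A$-modules $F$.
\end{corollary}

\begin{proof}
For each $n$ the module $F$ is free over $A'=k[x_1,\dots,x_n]$. Apply the theorem
and \ref{subring}.
\end{proof}

The next statement is the conjecture of Gruson discussed by Nakamura \cite{Na}.

\begin{corollary}\label{cor:gruson}
Let $k$ be a field, $A=k[x_1,\dots,x_n]$ with $n\ge1$, and $Q$ its field of fractions.
If $|A|=\aleph_c$, then $\Ext^i_A(Q,A)\ne0$ holds if and only if $i=\min\{n,c+1\}$.
\end{corollary}

\begin{proof}
Set $d=\min\{n,c+1\}$. Vanishing for $i<d$ is clear when $d=1$. When $d\ge2$ it follows from the
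theorem, applied to $k[x_1,\dots,x_d]$, and \ref{subring}. Vanishing for $i>d$ holds
because $A$ has global dimension $n$ and, for finite $c$, flat modules over a ring of
cardinality $\aleph_c$ have projective dimension at most $c+1$; see \cite{GJ}. Finally,
Nakamura \cite{Na} proved $\RHom_A(A_\fp/\fp A_\fp,A)\ne0$ for every prime ideal $\fp$.
The case $\fp=0$ forces $\Ext^d_A(Q,A)\ne0$.
\end{proof}

\begin{notes}
The vanishing of $\Ext^1_A(Q,A)$ for $k$ uncountable and $n\ge2$ goes back to Gruson
\cite{Gr}. In \cite{Na} the conjecture is obtained in cases where
$\min\{n,c+1\}\le2$. Inductions that trade one variable for one cardinal are familiar from
Osofsky's work \cite{Os} on the projective dimension of $Q$.
\end{notes}

\section{Counterexamples}\label{sec:counter}

In this section $k$ is a field with $|k|\ge\aleph_\omega$. We set $A=k[x_1,x_2,\dots]$, write
$Q$ for its field of fractions, and fix a free resolution $P$ of $Q$ over $A$.

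\begin{lemma}\label{lem:machine}
Let $B$ be a $k$-algebra and $Y$ an acyclic complex of free $B$-modules. Assume that $B$ is
commutative and of finite rank over $k$, or that each $Y_j$ is finite over $B$.

The complex $T=Y\otimes_kP$ is then totally acyclic over $B\otimes_kA$.
\end{lemma}

\begin{proof}
The modules in $T$ are free, and $T$ is acyclic because $Y$ is contractible over $k$.
A free $B\otimes_kA$-module has the form $B\otimes_kF$ with $F$ free over $A$, and one has
\[
\Hom_{B\otimes_kA}(T,B\otimes_kF)\cong\Hom_A(P,Z)
\quad\text{with}\quad Z=\Hom_B(Y,B\otimes_kF)\,.
\]
It suffices to prove that this complex is acyclic.

In the first case set $\omega=\Hom_k(B,k)$. From $B\otimes_kF\cong\Hom_k(\omega,F)$ one gets
\[
\Hom_A(P,Z)\cong\Hom_k(\omega\otimes_BY,\Hom_A(P,F))\,.
\]
By Corollary~\ref{cor:invisible} the complex $\Hom_A(P,F)$ is acyclic, hence contractible
over $k$. So the right hand side is acyclic.

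In the second case $Z\cong V\otimes_kF$ holds with $V=\Hom_B(Y,B)$. Over $k$ the complex $V$ is
homotopy equivalent to $\HH(V)$. Thus, over $A$ the complex $Z$ is homotopy equivalent to
$\prod_j\Shift^j(\HH_j(V)\otimes_kF)$. By Corollary~\ref{cor:invisible}, the functor
$\Hom_A(P,-)$ takes each factor to an acyclic complex, and it commutes with products.
\end{proof}

\begin{theorem}\label{thm:coherent}
Set $R=A[u,v]/(u,v)^2$ and $\fp=(u,v)R$. The commutative ring $R$ is coherent. There exist a
Gorenstein projective $R$-module $M$ and an injective $R$-module $I$, such that
\[
\Tor^R_n(I,M)\ne0\quad\text{and}\quad\Ext^n_R(M,R_\fp)\ne0\quad\text{for all}\quad n\ge1\,.
\]
In particular, one has $\Gfd_RM=\infty$ and $\Gpd_{R_\fp}M_\fp=\infty$.
\end{theorem}

\begin{proof}
Set $B=k[u,v]/(u,v)^2$, so that $R=B\otimes_kA$. This ring is the union of the noetherian
rings $B[x_1,\dots,x_n]$ along flat inclusions, so it is coherent.

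Let $V$ be a $k$-vector space of countably infinite rank, and choose an isomorphism
$(\alpha,\beta)\colon V\to V\oplus V$. Define a complex $Y$ by
\[
Y_j=B\otimes_kV\quad\text{and}\quad\partial_j=u\otimes\alpha+v\otimes\beta
\quad\text{for all}\quad j\in\mathbb Z\,.
\]
The differential kills $(u,v)\otimes_kV$ and maps $1\otimes V$ bijectively onto it, so $Y$ is
acyclic. By Lemma~\ref{lem:machine} the module $M=\Coker(T_1\to T_0)$, where
$T=Y\otimes_kP$, is Gorenstein projective.

Let $1^*,u^*,v^*$ be the basis of $\omega=\Hom_k(B,k)$ dual to $1,u,v$. In
$\omega\otimes_BY$ all boundaries lie in $1^*\otimes V$, and one has
$\partial(u^*\otimes a)=1^*\otimes\alpha(a)$. As $\alpha$ is not injective,
$\HH_n(\omega\otimes_BY)\ne0$ holds for every $n$.

The $A$-module $Q$ is injective, so $I=\Hom_A(R,Q)\cong\omega\otimes_kQ$ is injective over
$R$. One has $I\otimes_RT\cong(\omega\otimes_BY)\otimes_k(Q\otimes_AP)$ and
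$Q\otimes_AP\simeq Q$. For $n\ge1$ the K\"unneth formula gives
\[
\Tor_n^R(I,M)\cong\HH_n(I\otimes_RT)\cong\HH_n(\omega\otimes_BY)\otimes_kQ\ne0\,.
\]
Since $\Tor_n^R(I,-)$ vanishes on Gorenstein flat modules for $n\ge1$, dimension shifting
yields $\Gfd_RM=\infty$.

Finally, $R_\fp=B\otimes_kQ\cong\Hom_Q(I,Q)$ holds, so one gets
\[
\Ext^n_{R_\fp}(M_\fp,R_\fp)\cong\Ext^n_R(M,R_\fp)\cong\Hom_Q(\Tor^R_n(I,M),Q)\ne0
\]
for all $n\ge1$. This rules out finite Gorenstein projective dimension for $M_\fp$.
\end{proof}

\begin{theorem}\label{thm:flat}
Set $B=k\langle b_1,b_2,\dots\rangle/(b_jb_{j+1}\mid j\ge1)$. Over the ring
$\Gamma=B\otimes_kA$ there is a flat Gorenstein projective module that is not projective.
\end{theorem}

\begin{proof}
Let $Y$ be the following complex of left $B$-modules, with maps given by right
multiplication and with its first non-zero term in degree zero:
\[
0\to B\xrightarrow{\ b_1\ }B\xrightarrow{\ b_2\ }B\xrightarrow{\ b_3\ }\cdots
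\]
The words with no subword $b_jb_{j+1}$ form a basis of $B$. Right multiplication by $b_j$
kills those that end in $b_{j-1}$, and sends the others to distinct basis elements.
Thus $Y$ is acyclic. By Lemma~\ref{lem:machine} the complex $T=Y\otimes_kP$ is totally
acyclic. Set $M=\Coker(T_1\to T_0)$.

The cone of $P\to Q$ is an acyclic complex of flat $A$-modules with flat cycles. So for
each right $\Gamma$-module $N$ there is a quasi-isomorphism
\begin{equation}\label{eq:flat}
N\otimes_\Gamma T\cong(N\otimes_BY)\otimes_AP\longrightarrow(N\otimes_BY)\otimes_AQ\,.
\end{equation}
The target is zero in positive degrees. This gives $\Tor_1^\Gamma(N,M)=0$, so $M$ is flat.

Suppose $M$ is projective. Then $\Hom_\Gamma(T,M)$ is acyclic, so the surjection
$T_0\to M$ factors through $T_0\to T_{-1}$. This means that the inclusion $M\to T_{-1}$
splits, so its cokernel $M'$ is projective. Hence
$\HH_0(N\otimes_\Gamma T)\cong\Tor_1^\Gamma(N,M')=0$ holds for every $N$. However, for
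$N=A$, with each $b_j$ acting as zero, \eqref{eq:flat} gives
$\HH_0(N\otimes_\Gamma T)\cong Q$. This is a contradiction.
\end{proof}

\begin{notes}
When $|k|=\aleph_\omega$, the ring in Theorem~\ref{thm:coherent} has that cardinality. The results
of \cite{GJ} and \cite{CFrH} recalled in the introduction show that no smaller
coherent ring carries a Gorenstein projective module that is not Gorenstein flat. Acyclic
complexes over $k[u,v]/(u,v)^2$ that are not totally acyclic are well known; compare \cite{IK}.
The question answered by Theorem~\ref{thm:flat} is raised in \cite{BCE}.

We believe that a coherent counterexample, conditional on the existence of a strongly
compact cardinal, has been announced by C.~Zhang. We have not been able to consult that work,
and the construction above does not draw on it. Our results leave open the case of
noetherian rings that are not finite over a central subring.
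\end{notes}

\appendix
\section{Gorenstein dimensions}\label{app}

Here $\La$ denotes an arbitrary ring.

\begin{chunk}\label{a:coherent}
If $F$ is flat, then $F^+$ is injective. When $\La$ is right coherent, $I^+$ is flat for each
injective right module $I$, and each module $M$ has a \emph{flat preenvelope}: a map to a flat
module through which every map from $M$ to a flat module factors. See
\cite[\S\S3.2, 6.5]{EJ}.
\end{chunk}

\begin{chunk}\label{a:holm}
The class of Gorenstein projective modules is closed under extensions, direct summands, and
kernels of epimorphisms. One has $\Gpd_\La M\le s$ if and only if an $s$th syzygy of $M$, in any
projective resolution, is Gorenstein projective. See \cite[2.5, 2.20]{Ho}.

If $\La$ is right coherent and $\Gfd_\La M$ is finite, then $\Gfd_\La M\le s$ holds if and only if
$\Tor_n^\La(I,M)=0$ for all $n>s$ and all injective right modules $I$; see \cite[3.14]{Ho}.
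\end{chunk}

\begin{chunk}\label{a:pgf}
A module is \emph{PGF}, for `projectively coresolved Gorenstein flat', if it is a cokernel in an
acyclic complex $T$ of projective modules with $I\otimes_\La T$ acyclic for all injective right
modules $I$. \v{S}aroch and \v{S}\v{t}ov\'{\i}\v{c}ek \cite[4.9, 4.11]{SS} prove that these
modules form the left half of a complete hereditary cotorsion pair, and that for each Gorenstein
flat module $M$ there are exact sequences
\[
0\to F'\to L'\to M\to0\quad\text{and}\quad0\to M\to F\to L\to0
\]
with $F$ and $F'$ flat, and with $L$ and $L'$ PGF.
\end{chunk}

\begin{chunk}\label{a:neeman}
If $T$ is a complex of projective modules and $G$ is an acyclic complex of flat modules with flat
cycles, then $\Hom_\La(T,G)$ is acyclic; see Neeman \cite[8.6]{Ne}.
\end{chunk}

\begin{chunk}\label{a:rfd}
For a module $M$ over a commutative noetherian ring $R$, let $\Rfd_RM$ be the supremum of the
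integers $n$ such that $\Tor^R_n(U,M)\ne0$ for some module $U$ of finite flat dimension.
When $\Gfd_RM$ is finite it equals $\Rfd_RM$; see \cite[3.19]{Ho}. When $M$ is finite one has
$\Rfd_RM<\infty$; see \cite[1.1, 1.6]{AIL}.
\end{chunk}

\begin{thebibliography}{99}

\bibitem{AIL} L.~L. Avramov, S.~B. Iyengar, J. Lipman,
\emph{Reflexivity and rigidity for complexes, I. Commutative rings},
Algebra Number Theory \textbf{4} (2010), 47--86.

\bibitem{BCE} S. Bazzoni, M. Cort\'es-Izurdiaga, S. Estrada,
\emph{Periodic modules and acyclic complexes},
Algebr. Represent. Theory \textbf{23} (2020), 1861--1883.

\bibitem{BGH} D. Bravo, J. Gillespie, M. Hovey,
\emph{The stable module category of a general ring}, arXiv:1405.5768.

\bibitem{CFoH} L.~W. Christensen, H.-B. Foxby, H. Holm,
\emph{Derived category methods in commutative algebra}, Springer, Cham, 2024.

\bibitem{CFrH} L.~W. Christensen, A. Frankild, H. Holm,
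\emph{On Gorenstein projective, injective and flat dimensions---a functorial description with
applications}, J. Algebra \textbf{302} (2006), 231--279.

\bibitem{CKL} L.~W. Christensen, F. K\"oksal, L. Liang,
\emph{Gorenstein dimensions of unbounded complexes and change of base},
Sci. China Math. \textbf{60} (2017), 401--420.

\bibitem{CS} M. Cort\'es-Izurdiaga, J. \v{S}aroch,
\emph{The cotorsion pair generated by the Gorenstein projective modules and
$\lambda$-pure-injective modules}, arXiv:2104.08602.

\bibitem{EJ} E.~E. Enochs, O.~M.~G. Jenda,
\emph{Relative homological algebra}, de Gruyter, Berlin, 2000.

\bibitem{ET} M.~A. Esmkhani, M. Tousi,
\emph{Gorenstein homological dimensions and Auslander categories},
J. Algebra \textbf{308} (2007), 321--329.

\bibitem{Gr} L. Gruson,
\emph{Dimension homologique des modules plats sur un anneau commutatif noeth\'erien},
Symposia Mathematica XI, Academic Press, London, 1973, 243--254.

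\bibitem{GJ} L. Gruson, C.~U. Jensen,
\emph{Dimensions cohomologiques reli\'ees aux foncteurs $\varprojlim^{(i)}$},
Lecture Notes in Math. \textbf{867}, Springer, Berlin, 1981, 234--294.

\bibitem{Ha} R. Hartshorne, \emph{Residues and duality},
Lecture Notes in Math. \textbf{20}, Springer, Berlin, 1966.

\bibitem{Ho} H. Holm, \emph{Gorenstein homological dimensions},
J. Pure Appl. Algebra \textbf{189} (2004), 167--193.

\bibitem{IK} S. Iyengar, H. Krause,
\emph{Acyclicity versus total acyclicity for complexes over noetherian rings},
Doc. Math. \textbf{11} (2006), 207--240.

\bibitem{Jo} P. J{\o}rgensen,
\emph{Existence of Gorenstein projective resolutions and Tate cohomology},
J. Eur. Math. Soc. \textbf{9} (2007), 59--76.

\bibitem{MS} D. Murfet, S. Salarian,
\emph{Totally acyclic complexes over noetherian schemes},
Adv. Math. \textbf{226} (2011), 1096--1133.

\bibitem{Na} T. Nakamura,
\emph{Cosupports and minimal pure-injective resolutions of affine rings},
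J. Algebra \textbf{540} (2019), 198--205.

\bibitem{Ne} A. Neeman,
\emph{The homotopy category of flat modules, and Grothendieck duality},
Invent. Math. \textbf{174} (2008), 255--308.

\bibitem{Os} B.~L. Osofsky,
\emph{Homological dimension and the continuum hypothesis},
Trans. Amer. Math. Soc. \textbf{132} (1968), 217--230.

\bibitem{RG} M. Raynaud, L. Gruson,
\emph{Crit\`eres de platitude et de projectivit\'e},
Invent. Math. \textbf{13} (1971), 1--89.

\bibitem{SS} J. \v{S}aroch, J. \v{S}\v{t}ov\'{\i}\v{c}ek,
\emph{Singular compactness and definability for $\Sigma$-cotorsion and Gorenstein modules},
Selecta Math. (N.S.) \textbf{26} (2020), Paper No.~23.

\end{thebibliography}

\end{document}
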